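\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{growth}{Growth Lemma}
\newtheorem*{beau}{Beau Bounds}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\smallsetminus}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\mod}{\operatorname{mod}}

\begin{document}

\title[The primitive horseshoe]{Hyperbolicity of renormalization\\ for all primitive combinatorics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A copy of the Mandelbrot set $M$ is primitive if it is not attached to a hyperbolic component of smaller period. We consider the operator that takes a complex quadratic-like germ to its first primitive renormalization, with no restriction on the combinatorics, and prove that it has a uniformly hyperbolic horseshoe. We also show that all primitive copies are $K$-quasiconformal images of $M$ with a single $K$, and that the last $N$ symbols of the combinatorics determine the shape of a copy up to an error exponentially small in $N$.
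\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

A proper copy of the Mandelbrot set $M$ is {\it primitive} if the little Julia sets of the corresponding renormalizations are pairwise disjoint. Let us call it a {\it type} if it lies in no other primitive copy. A type may lie inside satellite copies, of any depth and with any rotation numbers. Every primitive copy is obtained by tuning from a unique finite sequence of types, its {\it address}.

A quadratic-like germ $f$ whose straightening belongs to a type has a first primitive renormalization $Rf$. The operator $R$ can be iterated forever on every infinitely renormalizable germ, except those whose renormalizations are eventually all satellite. We write $\CC(\nu)$ for the compact set of germs with connected Julia set and geometry bounded by $\nu$, and $B_f$ for the Banach space of perturbations of $f$ on a neighborhood of its Julia set of fixed size (see \S\ref{germs}).

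Our main result is the Renormalization Conjecture for $R$:

\begin{mainthm}
There are absolute constants $\mu>0$, $\lambda\in(0,1)$, $C$ and $N_0$ such that the following holds for every two-sided sequence of types $(M_k)_{k\in\Z}$.
\begin{itemize}
\item[(i)] There is exactly one orbit $f_{k+1}=Rf_k$, with $f_k$ of type $M_k$, that is contained in some $\CC(\nu)$. It lies in $\CC(\mu)$. Changing the types with $|k|>N$ moves $f_0$ by at most $C\lambda^N$.
\item[(ii)] If $g\in\CC(\nu)$ has successive types $M_0,M_1,\dots$, then $\dist(R^kg,f_k)\le C(\nu)\lambda^k$ for $k\ge k(\nu)$.
\item[(iii)] There is a $DR$-invariant splitting $B_{f_k}=E^s_k\oplus E^u_k$, with projections of norm at most $C$. The space $E_k^s$ is tangent to the hybrid class, $\dim E^u_k=1$, and for $N\ge N_0$,
$$
\|DR^Nv\|\le C\lambda^N\|v\|\ \text{ on }E_k^s,\qquad
\|DR^Nv\|\ge C^{-1}\lambda^{-N}\|v\|\ \text{ on }E_k^u .
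$$
\end{itemize}
\end{mainthm}

In the parameter plane we obtain two statements.

\begin{thm}\label{qc}
There is an absolute $K$ such that the straightening $M'\to M$ of every primitive copy extends to a $K$-quasiconformal homeomorphism of $\C$.
\end{thm}

\begin{thm}[Universality]\label{univ}
If the addresses of two primitive copies end with the same $N$ types, then the canonical homeomorphism between them extends to a $(1+C\lambda^N)$-quasiconformal homeomorphism of $\C$.

Moreover, let a holomorphic family cross transversally the hybrid class of a germ on which $R$ can be iterated forever. Then its $N$-th primitive copy around that germ is $(1+o(1))$-quasiconformally equivalent to the corresponding copy in $M$, as $N\to\infty$.
\end{thm}

\begin{cor}\label{shrink}
The diameter of a primitive copy is uniformly comparable with that of its main hyperbolic component. If the address of $M''$ continues the address of $M'$ by $N$ types, then $\diam M''\le C\lambda^N\diam M'$.
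\end{cor}

The first assertion is the comparison of diameters predicted in \cite[Conjecture 1.2]{D}, for primitive components. The second includes local connectivity of $M$ at the parameters under consideration.

\begin{rem}
For real combinatorics, the horseshoe is due to Sullivan, McMullen and Lyubich \cite{S,McM2,L2} in the bounded case and to Lyubich \cite{L3} in general. For bounded complex combinatorics it follows from \cite{L2} and the {\it a priori} bounds of Kahn \cite{K} and Dudko--Lyubich \cite{DL}. For unbounded complex combinatorics, bounds were obtained for high type \cite{L1}, under the decoration and molecule conditions \cite{KL2,KL3}, and for certain near-parabolic families \cite{KL4,KKL}. Theorem~\ref{qc} with $K$ depending on the copy is in \cite{L2}.
\end{rem}

\begin{rem}
We do not treat eventually satellite maps, for which quadratic-like bounds can fail, nor the satellite case of \cite[Conjecture 1.2]{D}. The horseshoe is understood as a space of two-sided orbits; we do not claim that $f_0$ determines its past.
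\end{rem}

The paper is arranged as follows.

In \S\ref{setup} we collect what is needed about germs and introduce {\it returns}, which are renormalizations whose critical point may escape after a long time.

In \S\ref{growth-sec} we prove the Growth Lemma. It takes the place of the Covering Lemma of \cite{KL1}, and its constants do not depend on the period.

In \S\ref{moduli} we show that every sufficiently deep primitive return has a definite modulus. The framework is Kahn's \cite{K}: wide rectangles, the Series Law, the absence of periodic arcs, and pseudo-quadratic-like maps.

Because the critical point is allowed to escape, these bounds hold on an open set of parameters. In \S\ref{copies} we use this to show that the renormalized quadratic families are uniformly transverse to the hybrid classes.

In \S\ref{horseshoe} we construct the horseshoe. The contraction argument there is the Schwarz Lemma method of Avila and Lyubich \cite{AL}, and the passage from contraction to universality follows \cite{L2}.

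\subsection{Terminology and Notation}
We let $P_c(z)=z^2+c$. The relations $\lesssim$, $\gtrsim$, $\asymp$ hold up to absolute constants, unless a dependence is indicated. The constant $C$ may change from line to line, and $\lambda<1$ may be increased finitely many times. We write ``qc'' for ``quasiconformal''. The {\it width} of a curve family is the reciprocal of its extremal length.

\section{Germs, returns, and chains}\label{setup}

\subsection{Germs}\label{germs}
Quadratic-like maps $f:U_f\to V_f$ are normalized by $f(z)=c+z^2+O(z^3)$. Such a map is {\it $\nu$-bounded} if $\mod(V_f\sm U_f)\ge\nu$ and $\diam V_f\le1/\nu$. We let $\CC(\nu)$ be the set of germs of $\nu$-bounded maps with connected filled Julia set $K(f)$.

We use the following standard facts \cite{DH2,McM1,L2}. The $\nu$-bounded maps whose critical point stays in $U_f$ for two iterates form a precompact family, and their domains contain definite neighborhoods of $K(f)$ and of $0$. The set $\CC(\nu)$ is compact, a germ in it is determined by its Taylor series at $0$, and the straightening is continuous on it. Hybrid equivalent germs in $\CC(\nu)$ are conjugate on definite neighborhoods of their Julia sets with dilatation depending only on $\nu$.

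The constant $\mu$ will be fixed in Theorem~\ref{improve}; we take it small enough that $P_c\in\CC(\mu)$ for $c\in M$. Choose $\eps_0$ so that the domains of the above $\mu$-bounded maps contain the $10\eps_0$-neighborhood of $K(f)\cup\{0\}$. Let $N_j(f)$ be the $j\eps_0$-neighborhood of $K(f)$ with its holes filled in. We set
$$
\dist(f,g)=\sup_{|z|\le\eps_0}|f(z)-g(z)|,
$$
and let $B_f$ be the space of bounded holomorphic functions $v$ on $N_1(f)$ with $v'(0)=v''(0)=0$.

If $f,g\in\CC(\mu)$ are close, then both are bounded on $N_3(f)$, since the Julia set is lower semicontinuous. By the Two Constants Theorem there is an absolute $\theta>0$ such that
\begin{equation}\label{two}
\sup_{N_2(f)}|f-g|\lesssim\dist(f,g)^\theta .
\end{equation}

\subsection{The hybrid lamination}
We need three results of Lyubich \cite[\S\S4--5]{L2}.
\begin{itemize}
\item[(L1)] Let $K(f)$ be connected. In the Banach space of normalized bounded functions on a sufficiently small Jordan neighborhood of $K(f)$, there is a {\it box} $\{\|h\|<1\}\times\{|z|<1\}$ around $f$ in which the hybrid classes passing near $f$ are disjoint graphs of holomorphic functions $z=\phi(h)$.
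\item[(L2)] The quadratic family is transverse to every hybrid class. Primitive renormalization is holomorphic and takes curves transverse to a hybrid class to curves transverse to a hybrid class.
\item[(L3)] The straightening of each primitive copy extends to a qc map of a neighborhood, and hence of $\C$.
\end{itemize}
By compactness, finitely many boxes serve all of $\CC(\mu)$.

\subsection{Returns and chains}
Let $f$ be either a quadratic-like map, with $w(f)=1/\mod(V_f\sm U_f)$, or a quadratic polynomial, with $U_f=V_f=\C$ and $w(f)=0$.

A {\it $\nu$-return} of period $n$ is a quadratic-like restriction $g=f^n:U\to V$ around $0$ which is $\nu$-bounded after normalization and for which $f(U),\dots,f^n(U)$ are pairwise disjoint. Its {\it depth} is the largest $k\le\infty$ such that $g^j(0)\in U$ for all $j\le k$. We always assume that the depth is at least $2$.

Extend $f$ to the sphere by straightening. Postcomposing it with a homeomorphism supported in $f(U)$, we can make $0$ periodic with period $n$. If the resulting Thurston map is equivalent to the center of a primitive copy $M'$, we say that the return is {\it primitive} and {\it belongs to} $M'$. This property survives continuous deformations, and also the replacement of $U$ by a domain containing a deep pullback of $U$. By tuning and Thurston rigidity \cite{DH2,DH3,M}, $P_c$ has a return of infinite depth belonging to $M'$ if and only if $c\in M'$.

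After a slight shrinking, $V$ has analytic boundary. A return of depth greater than $k$ then gives a {\it chain} of closed disks
$$
T_0=g^{-k}(\overline U),\qquad T_j=f^j(T_0),\quad 0\le j\le kn .
$$
We have $T_j\Subset T_{j+n}$, and any $n$ consecutive disks are disjoint. Put
$$
X_j=V_f\sm(T_j\cup\dots\cup T_{j+n-1}),\qquad\text{so that}\quad f^{-1}(X_{j+1})\subset X_j .
$$
The surfaces $X_j$ are canonically identified up to isotopy. The closed geodesics of $X_j$ parallel to the circles $\partial T_i$ are called {\it inner}. The geodesic parallel to $\partial V_f$, if there is one, has length at most $\pi w(f)$. A proper arc is {\it horizontal} if both of its ends lie on the disks.

\begin{lem}\label{levy}
For a primitive return and $s\ge1$, no essential horizontal arc has a horizontal lift under $f^{sn}$ homotopic to itself.
\end{lem}

\begin{proof}
The statement is topological, so we may check it for the center of $M'$, using the closed periodic Fatou components as disks. They are pairwise disjoint Jordan disks. An arc as in the statement would have iterated lifts of all orders homotopic to it. By hyperbolicity their diameters tend to $0$, whereas short proper arcs are inessential.
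\end{proof}

\section{Growth Lemma}\label{growth-sec}

Call a compact set $A\subset\C$ {\it admissible} if it is a closed Jordan disk, or a union of two disjoint ones that are joined by a curve family of width at least $1$. Let $u_A$ be its Green function with pole at $\infty$, extended by $0$ to $A$, and let $\omega_A$ be the harmonic measure.

\begin{lem}\label{green}
Let $A$ be admissible and let $\Omega\subset\C\sm A$ be a domain containing a neighborhood of $\infty$. If the curves joining $A$ to $\Omega$ have width at most $L\ge1$, then $u_A\ge e^{-CL}$ on $\Omega$.
\end{lem}

\begin{proof}
The surface $\hat\C\sm A$ is a disk or an annulus with core geodesic of length at least $\pi$. So its injectivity radius is bounded below, and the bottom of its spectrum is $1/4$.

Join $z\in\Omega$ to $\infty$ by a path $\sigma$ in $\Omega$. Let $h$ be the harmonic function equal to $1$ on $\sigma$ and $0$ on $A$. Then $\int|\nabla h|^2\le L$, and hence $\int h^2\le4L$ with respect to hyperbolic area. Each unit ball that is centered on $\sigma$ and does not contain $\sigma$ contributes a definite amount to $\int(h^2+|\nabla h|^2)$. Thus the hyperbolic distance $d$ from $z$ to $\infty$ is $O(L)$. Finally, $u_A(z)\ge\log\coth(d/2)\ge e^{-d}$.
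\end{proof}

\begin{growth}
Consider a chain with $n\ge w(f)$, in which the inner geodesics of $X_{j+n}$ have length at most $W\ge1$. Let $kn\le j\le i\le i'<j+n$, and put
$$
F=f^{kn},\qquad A'=T_i\cup T_{i'},\qquad A=T_{i-kn}\cup T_{i'-kn}.
$$
If $A$ is admissible, then $F^*\omega_{A'}\le\exp(C_k\sqrt W)\,\omega_A$ on $\partial A$.
\end{growth}

\begin{proof}
Constants in this proof may depend on $k$. Let $a,a'\in T_i$ realize the diameter of $T_i$, and let $m=j+2n-1-i$. Consider
$$
Z=\{f^l(0):1\le l\le kn+m\}\cup\{f^l(a),f^l(a'):0\le l\le m\},\qquad S=V_f\sm Z .
$$
The set $Z$ has $O(n)$ points, all of which lie in the disks of $X_{j+n}$.

These $n$ disks have disjoint collars of modulus $1/W$, contained in the funnels of $X_{j+n}$. The total hyperbolic $S$-area of the collars is $O(n)$. For a polynomial this is the Gauss--Bonnet formula. Otherwise we apply that formula inside a core curve of the outer funnel. The boundary term is $O(1+w(f))$, since the logarithmic gradient of a hyperbolic density is at most $2/(\text{distance to the boundary})$.

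Hence one of the collars, say that of $T_{i+r}$, has $S$-area $O(1)$. By the length-area inequality it contains a core curve of $S$-length $O(\sqrt W)$.

Pull this curve back along the chain. The disk it bounds meets no $T_l$ with $l\le i+r$ and $l\not\equiv i+r$ mod $n$. So the pullback passes the critical point only once per period. After $r$ steps we obtain a curve $\gamma$ around $T_i$. By the Schwarz Lemma it has length $O(\sqrt W)$ in
$$
S_0=V_f\sm\{a,a',f(0),\dots,f^{kn}(0)\}.
$$
It lies in a collar of $T_i$ of modulus at most $1$, so it has a point within $O(\diam T_i)$ of $T_i$.

After $kn$ more steps we obtain a curve around $T_{i-kn}$. Since $F$ is a covering over $S_0$, this curve is covered by $L=O(\sqrt W)$ lifts of unit balls of the universal cover of $S_0$, centered on $\gamma$. Do the same for $i'$. Let $\mathcal N$ be the union of the lifts of the concentric closed balls of radius $2$, and let $\Omega$ be the unbounded component of $\C\sm\mathcal N$.

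Every curve from $A$ to $\Omega$ passes through one of the lifted unit balls and then leaves the doubled ball. So these curves have width $O(L)$. By Lemma~\ref{green}, $u_A\ge\eps:=e^{-CL}$ on $\Omega$.

The doubled balls associated with $T_i$ lie within hyperbolic distance $O(L)$ of a point of $\gamma$ in $\C\sm\{a,a'\}$. By Schottky's Theorem, $|z-a|\le|a-a'|\exp(e^{CL})$ on them. Therefore $u_{A'}\le u_{T_i}\le e^{CL}$ on them, and similarly for $i'$.

The components of the domain of $F$ are simply connected. So $F$ is defined on $\C\sm\Omega$, and $u_{A'}\circ F\le e^{CL}$ there by the Maximum Principle. Applying the Maximum Principle again, on $\{0<u_A<\eps\}\subset\C\sm\Omega$, we get
$$
u_{A'}\circ F\le e^{CL}\eps^{-1}u_A .
$$
It remains to compare normal derivatives along $\partial A$.
\end{proof}

\section{Improving the moduli}\label{moduli}

\subsection{Short geodesics}
We use the boundary length $|I|$ and the bands described in the Appendix.

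\begin{lem}\label{short}
There is an absolute $W_0$ such that for every $\nu$ there is $k$ with the following property. For any primitive $\nu$-return with $n\ge w(f)$ and depth greater than $k$, the inner geodesics of $X_0$ have length at most $W_0$.
\end{lem}

\begin{proof}
Let $t$ be a large absolute constant, to be chosen below.

The moduli of the annuli $V\sm g^{-i}(U)$ increase with $i$. If one of them with $i<k$ exceeds $1$, then this annulus and its univalent pullbacks give the claim. Otherwise, for large $k$, some $t+10$ consecutive moduli are as close to each other as we wish.

By normality, the inclusions between these annuli are then close to rotations on compact sets, in uniformizing coordinates. So the annuli are related by $2$-qc maps equal to the identity near $\partial V$. Transporting these maps to the disks $f^r(U)$, we find a range $j_0\le j\le j_0+(t+6)n$ in which all the $X_j$ are $2$-qc equivalent, in the canonical isotopy class.

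Let $W$ be the largest length of an inner geodesic in this range. It suffices to bound $W$, since $X_0\supset X_{j_0}$. Any inner geodesic of $X_{j+n}$ pulls back, with degree at most $2$, to a curve around any prescribed disk of $X_j$. Hence all inner lengths in the range are $\asymp W$; compare \cite[Theorem 9.3]{McM1}. Assume that $W$ is large in terms of $t$.

\smallskip
{\it Step 1: an interval that is mapped injectively.}
The surface $X_{j_0}$ has at most $3n$ bands, and its inner boundary has total length $\asymp nW$. The bands reaching $\partial V_f$ account for $O(w(f))=O(n)$ of this. So some horizontal band contains a rectangle of width $\asymp W$.

Let $A$ be the union of the one or two disks it joins. The two sides on $\partial A$ of the middle third of the rectangle have length $\asymp W$. They have $\omega_A$-measure $O(e^{-cW})$, with $c>0$ absolute, since a path from $\infty$ to them must run along one of the outer thirds.

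Apply the Growth Lemma to $F=f^{(t+2)n}$. The image of each side has $\omega_{F(A)}$-measure less than $1/2$. One component of $F(A)$ has measure at least $1/2$, so the side mapped to it does not cover its boundary circle. Call this side $I$. Then $F$ is injective on $I$.

\smallskip
{\it Step 2: a moment of almost no expansion.}
Put $X^i=X_{j_0+(i+1)n}$ for $0\le i\le t$. By averaging, there are an absolute integer $s$ and a residue $a$ mod $n$ with the following property. For at least half of the indices $i$, the disk of residue $a$ in $X^i$ carries at most $s$ sides of bands, and its non-horizontal ones have total length at most $s$. Call these indices {\it good}.

Let $I_i$ be the forward image of $I$ on the disk of residue $a$ in $X^i$, so that $g(I_i)=I_{i+1}$. By (A1), the map $f$ does not contract boundary length from $X_j$ to $X_{j+1}$. Together with the $2$-qc equivalence, which preserves length up to a bounded factor and a bounded additive error, this gives
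$$
W\lesssim|I_0|\le|I_1|\le\dots\le|I_t|\le W .
$$
So there is a good $i\le t-s$ with $|I_{i+s}|-|I_i|=O(W/t)$.

By (A2), $X^i$ contains a rectangle $\Pi$ with essential horizontal leaves, based on an interval $I'\subset I_i$, of width
$$
w=|I'|/\pi+O(1)\asymp W .
$$
Since $g^s$ contracts no subinterval of $I_i$, we have $|g^sI'|\le|I'|+O(W/t)$.

\smallskip
{\it Step 3: most leaves are unbroken.}
Call a leaf of $\Pi$ {\it broken} if it is not contained in $X'=g^{-s}(X^{i+s})\subset X^i$. Let $b$ be the width of the broken leaves. The first and the last segment in $X'$ of a broken leaf are disjoint essential arcs of $X'$. Let $w_1$ and $w_2$ be the widths of these two families of segments.

The first segments and the unbroken leaves are disjoint essential arcs of $X'$ starting on $I'$. By (A1),
$$
(w-b)+w_1\le|g^sI'|/\pi+O(1)\le w+O(W/t+1).
$$
The last segments end on a boundary circle of $X'$ of length at most $2^sW$, so $w_2\lesssim W$. The Series Law $1/b\ge1/w_1+1/w_2$ gives $w_1\ge b+b^2/w_2$. Hence $b^2\lesssim W(W/t+1)$. We now fix $t$ so large that $b\le w/2$.

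\smallskip
{\it Step 4: a periodic arc.}
By (A2), there are $s$ homotopy classes of arcs in $X^i$ that contain all essential arcs starting on the disk of residue $a$, except for a family of width $O(1)$ in the covering annulus. By qc equivalence, the same classes serve in $X^{i+1},\dots,X^{i+s}$.

The exceptional families have width $O(1)$ after lifting by $g^l$, $l\le s$, while the unbroken leaves have width $\asymp W$. So for some unbroken leaf $\sigma$, all of the $s+1$ arcs $\sigma,g(\sigma),\dots,g^s(\sigma)$ belong to these classes. Two of them are homotopic, and one of the two is a lift of the other. This contradicts Lemma~\ref{levy}.
\end{proof}

\subsection{Back to quadratic-like maps}
A {\it pseudo-quadratic-like map} is a pair $(\iota,g)$ of holomorphic maps $\mathbf U'\to\mathbf U$ between disks, where $\iota$ is an immersion, $g$ is a double branched covering, and $\iota^{-1}(K)=g^{-1}(K)$ for a full continuum $K$. By Kahn's theorem (\cite{K}; see also \cite[\S3.1]{KL2}), $g\circ\iota^{-1}$ has a quadratic-like restriction around $K$ whose modulus is bounded below in terms of $\mod(\mathbf U\sm K)$.

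\begin{thm}[Improving of the moduli]\label{improve}
There is an absolute $\mu>0$ such that for every $\nu$ there is $k=k(\nu)$ with the following property. If $g:U\to V$ is a primitive $\nu$-return with $n\ge w(f)$ and depth at least $k$, then $f$ has a $\mu$-return $U'\to V'$ with $U'\supset g^{-k}(U)$, belonging to the same copy.
\end{thm}

\begin{proof}
Fix $\nu$ and take any sequence of such returns with depths tending to $\infty$. It suffices to verify the conclusion, with an absolute $\mu$ and some fixed $k$, along a subsequence. We may assume that the normalized returns converge to a map with connected filled Julia set $K$.

Let $T^i=g^{-i}(\overline U)$. Let $X^{(i)}$ be the complement in $V_f$ of $T^i$ and its first $n-1$ pullbacks along the chain. Let $\mathbf U^i$ be the disk obtained by gluing $T^i$ to the covering annulus of $X^{(i)}$ associated with $\partial T^i$. It contains a copy of $V$.

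By Lemma~\ref{short}, $\mod(\mathbf U^i\sm T^i)\ge\pi/W_0$ for $i\ge i(\nu)$. The projection $\mathbf U^i\to\C$ is injective on $T^i$ together with the inner half of this annulus.

The inclusion $X^{(i)}\subset X^{(i+1)}$ lifts to an embedding $\mathbf U^i\to\mathbf U^{i+1}$. The inclusion $g^{-1}(X^{(i)})\subset X^{(i+1)}$ lifts to an immersion into $\mathbf U^{i+1}$ of the double cover of $\mathbf U^i$ branched over $g(0)$. This immersion is the identity on $T^{i+1}$ and maps no other point to $T^{i+1}$.

Uniformize the $\mathbf U^i$ by round disks, with derivative $1$ at the origin. The above maps form normal families. Pass to the limit along the sequence for each $i$, and then take the increasing union over $i$. We obtain a pseudo-quadratic-like map with filled Julia set $K$ and $\mod(\mathbf U\sm K)\ge\pi/W_0$. (If $\mathbf U=\C$, it is a polynomial.) The projection to the plane is univalent on a collar of $K$ of definite modulus.

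By Kahn's theorem, the limit has a quadratic-like restriction of definite modulus. In particular, $\diam K\asymp1$. Let $\eps$ be a small absolute constant. After a bounded number of pullbacks, the restriction lies in the $\eps$-neighborhood of $K$. After a slight shrinking, it persists along the tail of our sequence as a $\mu$-bounded map $f^n:U'\to V'$, with $\mu$ absolute. Moreover, $U'\supset T^k$ for some fixed large $k$.

The $n-1$ inverse branches along the chain are univalent on $T^k$ together with its funnel in $X^{(k)}$. By the Koebe Theorem, if $\eps$ is small, they take $V'$ into the other disks of $X^{(k)}$ together with their funnels. These sets are pairwise disjoint, so $U'\to V'$ is a return.
\end{proof}

The period of $R^kf$ with respect to $f$ is at least $3^k$. So the case of infinite depth gives:

\begin{beau}
If $f\in\CC(\nu)$ and $R^kf$ is defined, with $k\ge1$ and $3^k\ge1/\nu$, then $R^kf\in\CC(\mu)$. Every primitive renormalization of a quadratic polynomial belongs to $\CC(\mu)$.
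\end{beau}

\section{Geometry of the primitive copies}\label{copies}

\subsection{Uniform transversality}
Let $M'$ be a primitive copy of period $n$ and diameter $d$. The normalization of $P_c^n$ is
$$
g_c(z)=a(c)\,P_c^n(z/a(c)),\qquad a(c)=(P_c^{n-1})'(c).
$$
We write $\dot g_c$ for its derivative with respect to $c$.

\begin{prop}\label{trans}
There is an absolute $r>0$ such that, for every $M'$ and every $c\in M'$:
\begin{itemize}
\item[(a)] for $|c'-c|<rd$, the map $g_{c'}$ is uniformly bounded on $N_2(g_c)$, and its perturbed quadratic-like germ comes from a return belonging to $M'$;
\item[(b)] in every limit of pairs $(g_c,\,d\cdot\dot g_c)$, with $M'$ and $c$ varying, the vector is transverse to the hybrid class of the germ.
\end{itemize}
Moreover, $d\to0$ as $n\to\infty$.
\end{prop}

\begin{proof}
Let $k=k(\mu/2)$ be given by Theorem~\ref{improve}.

\smallskip
{\it Step 1: almost periodic orbits escape slowly.}
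There is an absolute $\delta>0$ with the following property. If a $(\mu/2)$-return has depth at least $t$, and
$$
|g^t(0)-g^{t'}(0)|<\delta,\qquad k+3\le t'\le t-2,
$$
then its depth is at least $t+k$.

Indeed, suppose that the depth is $t+j$ with $j<k$. Then the two points are separated by the annulus between $D=g^{-j-2}(U)$ and $g^{-1+(-j)}(U)=g(D)$, which has definite modulus. By the normalization, the square of the conformal radius of $D$ at $0$ equals the conformal radius of $g(D)$ at $g(0)\in D$. So $(\diam D)^2\gtrsim\diam D$, that is, $\diam D\gtrsim1$. The two points are therefore a definite distance apart.

Now let $c\in M'$. The critical orbit of $g_c$ is uniformly bounded. So there are $t,t'$ as above, bounded by an absolute constant, such that the polynomial
$$
\Phi(c')=g_{c'}^t(0)-g_{c'}^{t'}(0)=a(c')\big(P_{c'}^{tn}(0)-P_{c'}^{t'n}(0)\big)
$$
satisfies $|\Phi(c)|<\delta/2$. Let $\Omega'\subset\Omega$ be the components containing $c$ of $\{|\Phi|<\delta/2\}$ and $\{|\Phi|<\delta\}$. Both are simply connected.

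\smallskip
{\it Step 2: the return persists over $\Omega$.}
We claim that the return at $c$ continues along every path in $\Omega$ as a $\mu$-return belonging to $M'$, of depth at least $t+k$.

By compactness, a limit of such returns is a $\mu$-return of depth at least $t$. Here $a(c')$ stays away from $0$, since otherwise $V$ would swallow the other disks. After a slight shrinking, the limit persists at nearby parameters as a $(\mu/2)$-return of depth at least $t$. By Step 1, its depth is at least $t+k$. Theorem~\ref{improve} replaces it with a $\mu$-return of depth at least $t$, and Step 1 applies once more. This proves the claim.

It follows that the values $g_{c'}(z)$, $|z|\le\eps_0$, are uniformly bounded holomorphic functions of $c'\in\Omega$. We deduce the following equicontinuity:

\smallskip
\noindent$(*)$ For every small $\eps$ there is $\eta>0$ such that, if the return at $c_1\in\Omega$ is an $\eps$-perturbation on $N_2(g)$ of a germ $g\in\CC(\mu)$, then it remains a $2\eps$-perturbation on the hyperbolic $\eta$-ball of $\Omega$ around $c_1$.

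\smallskip
Indeed, as long as it is a $2\eps$-perturbation, its Julia set is close to every point of $J(g)$. So it is uniformly bounded on $N_3(g)$. As in (\ref{two}), it then differs from $g_{c_1}$ on $N_2(g)$ by $O(\eta^\theta)<\eps$.

\smallskip
{\it Step 3: $\Phi:\Omega\to\delta\D$ has bounded degree.}
At a zero of $\Phi$ in $\Omega$, the return has infinite depth, so the zero belongs to $M'$. Its straightening $\hat c$ solves $P_{\hat c}^t(0)=P_{\hat c}^{t'}(0)$. Hence there are at most $2^t$ such zeros in all of $M'$.

Strictly preperiodic zeros are simple \cite{DH1}. For a center, write $c_j=P_{c'}^j(0)$ and $p=(t-t')n$. Then
$$
\Phi=a\,c_p^2\prod_{j=1}^{t'n-1}(c_{j+p}+c_j).
$$
Only the factors for which $j$ is a multiple of the period $n_*\ge n$ of the center vanish there. The function $c_{n_*}$ has a simple zero \cite{DH1}, and $c_{ln_*}=c_{n_*}+O(c_{n_*}^2)$. So the multiplicity is at most $t'+1$.

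Uniformize $\Omega$ by $\D$, with $c$ at the origin. Then $\Phi/\delta$ becomes a Blaschke product of bounded degree. So $\Omega'$ has bounded hyperbolic diameter in $\Omega$, and it contains a definite ball around a zero of $\Phi$. By the Koebe Theorem,
$$
s:=\dist(c,\partial\Omega)\asymp\diam\Omega' .
$$

\smallskip
{\it Step 4: transversality at scale $s$.}
Take any sequence of such data, with $t,t'$ fixed. By $(*)$, a subsequence of the families converges near the origin of $\D$ to a holomorphic family through some $g_\infty\in\CC(\mu)$. The Blaschke products converge to a nonconstant one.

The limit family does not lie in the hybrid class of $g_\infty$. If it did, then $(*)$ and analytic continuation in the boxes of (L1) would extend this property along $\D$, by steps of definite hyperbolic size. We would reach a zero of $\Phi$. The relation $g^t(0)=g^{t'}(0)$ would then hold on the whole hybrid class, and the limit of $\Phi$ would vanish identically.

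In a box around $g_\infty$, let $z=\phi(h)$ be the hybrid class of $g_c$. Consider the function $z-\phi(h)$ along the approximating family. Its zeros are parameters of $M'$ with the same straightening as $c$, so $c$ is its only zero. This zero is simple by (L2). By the Hurwitz Theorem, the limit function has a simple zero too. Thus the limit family is transverse, and (a), (b) hold with $s$ in place of $d$.

\smallskip
{\it Step 5: $s\asymp d$.}
By Step 4, $\diam\Omega'\asymp1/\|\dot g_c\|$ for every $c\in\Omega'\cap M'$. The sets $\Omega'$, for all $c\in M'$ and all the allowed $t,t'$, form an open cover of the connected set $M'$. Each contains a zero of its $\Phi$ in $M'$, so their number is bounded. Two of them that share a point of $M'$ have comparable diameters. Hence all their diameters are comparable, and $d\lesssim s$.

Conversely, each limit family in Step 4 crosses other hybrid classes arbitrarily near $g_\infty$, since $M$ has no isolated points. These crossings persist and give points of $M'$. So $s\lesssim d$.

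Finally, suppose that $d$ stays bounded below while $n\to\infty$. Take $c\in\partial M'\subset\partial M$. Along a subsequence, the domains $\Omega$ contain a fixed disk centered on $\partial M$, and hence a fixed parameter outside $M$. But at that parameter $\Phi\to\infty$.
\end{proof}

\subsection{Quasiconformal copies}

\begin{proof}[Proof of Theorem~\ref{qc}]
By (L3), each copy has a finite optimal dilatation. Suppose that these tend to $\infty$ along a sequence $M^l$. Rescale the parameter so that $M^l$ has diameter $1$ and contains $0$. By Proposition~\ref{trans}, we may assume that the $M^l$ converge in the Hausdorff metric and that the families $g^l$ converge near each point of the limit set. The limit families are transverse to the hybrid classes.

For large $l$ and $l'$, consider the families $g^l+\tau(g^{l'}-g^l)$ with $|\tau|<2$. By (L1) and the Rouch\'e Theorem, each $c\in M^l$ has exactly one nearby parameter $c(\tau)$ at which this family is hybrid equivalent to $g^l_c$. It depends holomorphically on $\tau$. Different points do not collide, as they represent different hybrid classes. By Proposition~\ref{trans}(a), $c\mapsto c(1)$ is the canonical homeomorphism $M^l\to M^{l'}$.

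By the extended $\lambda$-lemma \cite{Sl}, this homeomorphism has a $3$-qc extension to $\C$. Fixing $l$ and letting $l'\to\infty$, we reach a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{shrink}]
A $K$-qc homeomorphism of $\C$ is quasisymmetric with a modulus depending only on $K$. This gives the first assertion.

For the second, the straightening of $M'$ takes $M''$ to a primitive copy of period at least $3^N$. By Proposition~\ref{trans}, that copy is small when $N$ is large. By quasisymmetry, $\diam M''\le\frac12\diam M'$ once $N$ exceeds an absolute constant. Now iterate.
\end{proof}

\section{The horseshoe}\label{horseshoe}

\subsection{Contraction along hybrid classes}

\begin{lem}\label{contract}
If $f,\tilde f\in\CC(\nu)$ are hybrid equivalent and $R^jf$ is defined, with $j\ge j(\nu)$, then $\dist(R^jf,R^j\tilde f)\le C(\nu)\lambda^j$.
\end{lem}

\begin{proof}
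Two hybrid equivalent germs of $\CC(\mu)$ are conjugate with bounded dilatation. Multiplying the Beltrami coefficient by a complex parameter, we include them in a holomorphic family $f_\tau$, $\tau\in\D$, within their hybrid class. We can arrange that $f_0=f$, $f_\kappa=\tilde f$ and $f_\tau\in\CC(\nu_0)$, where $\kappa<1$ and $\nu_0$ are absolute.

By the Beau Bounds, there is an absolute $N$ such that $R^j$ maps $\CC(\nu_0)$ into $\CC(\mu)$ for $j\ge N$. For such $j$, let $a_j$ and $b_j$ be the suprema of $\dist(R^jf,R^j\tilde f)$ over hybrid equivalent pairs in $\CC(\mu)$ and in $\CC(\nu_0)$, respectively. They are uniformly bounded, and $b_{j+N}\le a_j$.

The Schwarz Lemma, applied to $\tau\mapsto R^jf_\tau(z)-R^jf(z)$, gives $a_j\le\kappa b_j$. So $a_j$ decays exponentially. A pair in $\CC(\nu)$ enters $\CC(\mu)$ after a number of steps depending only on $\nu$.
\end{proof}

\subsection{Proof of the Main Theorem}
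By Corollary~\ref{shrink}, there is a unique parameter $c_k$ with successive types $M_k,M_{k+1},\dots$. Every germ with these types is hybrid equivalent to $P_{c_k}$.

\smallskip
{\it Parts {\rm(i)} and {\rm(ii)}.}
The germs $RP_{c_{k-1}}$ and $P_{c_k}$ are hybrid equivalent and belong to $\CC(\mu)$. By Lemma~\ref{contract}, the limit
$$
f_k=\lim_{l\to\infty}R^lP_{c_{k-l}}\in\CC(\mu)
$$
exists, and the convergence has rate $\lambda^l$. By continuity, $f_k$ is hybrid equivalent to $P_{c_k}$, and $Rf_k=f_{k+1}$. Lemma~\ref{contract} gives (ii). Applied from arbitrarily far in the past, it also gives uniqueness.

Suppose that two sequences agree for $|k|\le N$, and let $M'$ be the copy with address $M_{-N},\dots,M_{-1}$. By Corollary~\ref{shrink}, the two parameters $c_{-N}$ and $\tilde c_{-N}$ are within $C\lambda^N\diam M'$ of each other. By Proposition~\ref{trans}(a), their $N$-th renormalizations are $C\lambda^N$-close. These are in turn $C\lambda^N$-close to $f_0$ and $\tilde f_0$.

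\smallskip
{\it Part {\rm(iii)}.}
Each $f\in\CC(\mu)$ has a representative of definite modulus inside $N_1(f)$. Apply Theorem~\ref{improve} to this representative. For $N\ge N_0$, it shows that $R^N$ is a holomorphic map from a neighborhood of $f$ in $f+B_f$ to $R^Nf+B_{R^Nf}$.

Let $E^s_k\subset B_{f_k}$ be the hyperplane tangent to the hybrid class. By (L1), a unit vector $v\in E^s_k$ is tangent to a holomorphic disk of definite radius that lies in the hybrid class and in some fixed $\CC(\nu)$. By Lemma~\ref{contract} and (\ref{two}), $R^N$ maps this disk into a ball of radius $C\lambda^N$ around $f_{k+N}$. The Cauchy inequality gives the stable estimate.

For $l>-k$, let $d_{l,k}$ be the diameter of the copy with address $M_{-l},\dots,M_{k-1}$. Put
$$
v_{l,k}=d_{l,k}\,\frac{\partial}{\partial c}R^{l+k}P_c\Big|_{c=c_{-l}} .
$$
By Proposition~\ref{trans}(a) and a diagonal process, $v_{l,k}\to v_k\in B_{f_k}$ for all $k$, along a sequence $l\to\infty$.

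The set of all limit pairs in Proposition~\ref{trans}(b) is compact and consists of transverse pairs. Hence both $\|v_k\|$ and the distance from $v_k$ to $E^s_k$ are $\asymp1$. Let $E^u_k=\C v_k$. By the chain rule,
$$
DR^Nv_{l,k}=\frac{d_{l,k}}{d_{l,k+N}}\,v_{l,k+N},
$$
and the ratio is at least $C^{-1}\lambda^{-N}$ by Corollary~\ref{shrink}. For fixed $k$ and $N$, the left-hand side converges to $DR^Nv_k$. So the lines $E^u_k$ are invariant and satisfy the unstable estimate. \qed

\subsection{Universality}
Consider a box of (L1), with coordinates changed so that one of the hybrid classes is $\{z=0\}$.

\begin{lem}\label{holonomy}
Let $\eps,\rho>0$ be small. Let $h=h_0(z)$ and $h=h_1(z)$ be holomorphic graphs over $\{|z|\le\rho\}$ with $\|h_0\|,\|h_1\|\le\eps$. On the hybrid classes that meet the first graph over $\{|z|\le\rho^{10}\}$, the holonomy to the second graph extends, in the coordinate $z$, to a $(1+O(\eps))$-qc homeomorphism of $\C$.
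\end{lem}

\begin{proof}
Such a class, unless it is $\{z=0\}$, is the graph of a nonvanishing function $\phi$ with $|\phi|<1$. By the Harnack inequality, $|\phi|<\rho/2$ for $\|h\|\le1/2$. By the Rouch\'e Theorem, the class meets the graph of $h_0+\tau(h_1-h_0)$ exactly once for each $|\tau|<1/(8\eps)$. This defines a holomorphic motion, to which we apply \cite{Sl}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{univ}]
By Theorem~\ref{qc}, we may assume that $N$ is large. Let $M'$ and $M''$ be the two copies. Deleting the last $[N/2]$ types from their addresses, we obtain larger copies. Consider the two renormalized families over these larger copies, each rescaled by the diameter of its copy.

At the centers of $M'$ and $M''$, the two families pass through hybrid equivalent germs. By Lemma~\ref{contract} and (\ref{two}), these germs are $O(\lambda^{N/2})$-close. Take a box centered at the first one. By Proposition~\ref{trans}, both families are graphs of bounded slope over a definite disk in the $z$-plane. By Corollary~\ref{shrink}, $M'$ lies over $\{|z|\lesssim\lambda^{N/2}\}$.

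Apply Lemma~\ref{holonomy} with $\rho=\lambda^{N/40}$ and $\eps=O(\rho)$. The change from the rescaled parameter to $z$ is univalent on a definite disk. So its restriction to the copy extends to $\C$ with dilatation exponentially close to $1$. This proves the first assertion.

For the second, fix a large $j$ and apply $R^j$ to the given family and to the quadratic family. By (L2), we obtain two curves transverse to one hybrid class. They cross it at points that are exponentially close in $j$. For sufficiently small $\rho$, Lemma~\ref{holonomy} applies to them with $\eps$ exponentially small in $j$. By Corollary~\ref{shrink}, it covers the $N$-th copies for all large $N$. Now let $j\to\infty$.
\end{proof}

\section{Appendix: Boundary length and bands}

Let $X$ be the complement of $n$ disjoint closed Jordan disks in a disk or in $\C$. We recall two standard facts; compare the canonical foliation of \cite{K}.

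\subsection{Boundary length}
The covering annulus associated with a boundary circle is a flat cylinder of height $\pi$. Its circumference is the length of the corresponding closed geodesic. The flat metric defines the length $|I|$ of an interval $I$ on that circle.

\smallskip
\noindent{\bf(A1)} {\it Essential proper arcs starting on $I$ lift to curves joining $I$ to the opposite end of the cylinder, and these curves have width between $|I|/\pi$ and $|I|/\pi+2$. Boundary length is preserved locally by coverings. If $X'\subset X$ share a boundary circle, then $|I|_X\le|I|_{X'}$ on it.}

\smallskip
For the width estimate, use the flat metric on the rectangle over $I$, enlarged by a square on each side. For the last assertion, apply the Maximum Principle to the height functions of the two cylinders.

\subsection{Bands}
The cut locus of the boundary geodesics in the convex core of $X$ is a graph with at most $3n$ edges, dual to pairwise non-homotopic essential arcs. The geodesics orthogonal to the boundary that end on a given edge sweep out a {\it band}. The bands tile $X$. Each has two {\it sides}, of equal length, on the boundary of $X$.

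\smallskip
\noindent{\bf(A2)} {\it Each band contains a conformal rectangle with essential leaves whose bases fill its sides up to length $O(1)$. The leaves over a subinterval $I$ of a base have width $|I|/\pi+O(1)$. If a boundary circle carries $s$ sides, then the essential arcs starting on it that are not homotopic to one of these bands have width $O(s)$, even when lifted to the covering annulus.}

\smallskip
Indeed, represent the universal cover as a strip of height $\pi$, with the edge on its central line. At distance $x$ from the ends of a side, the orthogonal geodesics are $O(e^{-x})$-close to vertical segments, and boundary length agrees with Euclidean length up to a factor $1+O(e^{-x})$. This gives the rectangles; for a band with short sides we take the empty one. An arc in none of the listed classes either starts within bounded distance of an end of a side, or crosses a square at the end of one of the rectangles. Each possibility accounts for width $O(s)$.

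\begin{thebibliography}{McM2}

\bibitem[AL]{AL} A. Avila, M. Lyubich. The full renormalization horseshoe for unimodal maps of higher degree: exponential contraction along hybrid classes. Publ. Math. IH\'ES 114 (2011), 171--223.

\bibitem[D]{D} D. Dudko. On the MLC Conjecture and the Renormalization Theory in Complex Dynamics. arXiv:2512.24171.

\bibitem[DH1]{DH1} A. Douady, J. H. Hubbard. \'Etude dynamique des polyn\^omes complexes. Publ. Math. d'Orsay, 1984--85.

\bibitem[DH2]{DH2} A. Douady, J. H. Hubbard. On the dynamics of polynomial-like mappings. Ann. Sci. \'ENS 18 (1985), 287--343.

\bibitem[DH3]{DH3} A. Douady, J. H. Hubbard. A proof of Thurston's topological characterization of rational functions. Acta Math. 171 (1993), 263--297.

\bibitem[DL]{DL} D. Dudko, M. Lyubich. MLC at Feigenbaum points. arXiv:2309.02107.

\bibitem[K]{K} J. Kahn. A priori bounds for some infinitely renormalizable quadratics: I. Bounded primitive combinatorics. arXiv:math/0609045.

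\bibitem[KKL]{KKL} J. Kahn, A. Kapiamba, M. Lyubich. MLC for parabolically bounded primitive renormalization. arXiv:2606.27272.

\bibitem[KL1]{KL1} J. Kahn, M. Lyubich. The Quasi-Additivity Law in conformal geometry. Ann. of Math. 169 (2009), 561--593.

\bibitem[KL2]{KL2} J. Kahn, M. Lyubich. A priori bounds for some infinitely renormalizable quadratics: II. Decorations. arXiv:math/0609046.

\bibitem[KL3]{KL3} J. Kahn, M. Lyubich. A priori bounds for some infinitely renormalizable quadratics: III. Molecules. In: Complex Dynamics: Families and Friends, A K Peters, 2009.

\bibitem[KL4]{KL4} J. Kahn, M. Lyubich. A priori bounds for some infinitely renormalizable quadratic: IV. Elephant Eyes. arXiv:2601.21905.

\bibitem[L1]{L1} M. Lyubich. Dynamics of quadratic polynomials, I--II. Acta Math. 178 (1997), 185--297.

\bibitem[L2]{L2} M. Lyubich. Feigenbaum--Coullet--Tresser universality and Milnor's hairiness conjecture. Ann. of Math. 149 (1999), 319--420.

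\bibitem[L3]{L3} M. Lyubich. Almost every real quadratic map is either regular or stochastic. Ann. of Math. 156 (2002), 1--78.

\bibitem[McM1]{McM1} C. McMullen. Complex dynamics and renormalization. Princeton University Press, 1994.

\bibitem[McM2]{McM2} C. McMullen. Renormalization and 3-manifolds which fiber over the circle. Princeton University Press, 1996.

\bibitem[M]{M} J. Milnor. Periodic orbits, external rays and the Mandelbrot set: an expository account. Ast\'erisque 261 (2000), 277--333.

\bibitem[Sl]{Sl} Z. S{\l}odkowski. Holomorphic motions and polynomial hulls. Proc. AMS 111 (1991), 347--355.

\bibitem[S]{S} D. Sullivan. Bounds, quadratic differentials, and renormalization conjectures. AMS Centennial Publications II (1992), 417--466.

\end{thebibliography}

\end{document}
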